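\documentclass{article}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newenvironment{proofs}[1][Proof]{\noindent{\bf #1.}\hspace*{1em}}{\hfill$\Box$\bigskip}
\newcommand{\prob}[3]{\begin{description}\item[Name:] #1\item[Given:] #2\item[Question:] #3\end{description}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\conv}{\operatorname{conv}}
\newcommand{\loss}{\operatorname{loss}}

\title{High-Multiplicity Scheduling with a Subquadratic Exponent}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\sloppy
\maketitle

\begin{abstract}
When a scheduling problem has many jobs of only $d$ types, it is natural to list each type once, with its count in binary. Fitzsimmons and Hemaspaandra showed that in this representation, scheduling on uniform machines is in P for every fixed set of job lengths. The running time has since been lowered to $p^{O(d)}$ times a polynomial, where $p$ is the largest length. But for unrelated machines, and for machines that limit their number of jobs, the known exponents are quadratic in $d$. We get below the quadratic exponent in both cases. For every fixed set of job lengths, we solve high-multiplicity scheduling on unrelated machines in time $2^{O(d^{3/2}\log d)}$ times a polynomial. The algorithm also decides integer programs with $d$ equations, bounded variables, and coefficients of size at most $\Delta$ in time $(2d\Delta)^{O(d^{3/2})}$ times a polynomial, which answers a question of Rohwedder and W\k{e}grzycki. For uniform machines with any fixed number of resources we obtain the bound $(2p)^{O(d)}$. These results give faster algorithms for manipulation, control, and bribery of high-multiplicity elections.
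\end{abstract}

\section{Introduction}

In many scheduling problems the jobs fall into a few types, just as the voters of an election often cast only a few distinct votes. High-multiplicity representation lists each type once, along with its count in binary. An efficient algorithm then has no time to look at the jobs one by one.

Fitzsimmons and Hemaspaandra~\cite[Theorem~5]{FH19} showed that high-multiplicity scheduling on uniform parallel machines is in P whenever the set of job lengths is fixed. This also follows from work of Knop and Kouteck\'y~\cite{KK18} on $n$-fold integer programming. Let $d$ be the number of job types and $p$ the largest length, and ignore factors polynomial in the input length. The $n$-fold method gives time $p^{O(d^2)}$, even on \emph{unrelated} machines, where the length of a job depends arbitrarily on the machine. Kouteck\'y and Zink~\cite{KZ20} asked whether this quadratic exponent can be improved. They also showed that some dependence on the lengths is needed, since uniform machines are NP-hard with six job types. (Identical machines are easier~\cite{GR20,KK26}.)

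Rohwedder~\cite{Roh25} obtained time $p^{O(d)}$ for uniform machines, and Jansen, Ohnesorge, and Schumacher~\cite{JOS26} recently extended this approach to multiple knapsack. Reductions from satisfiability suggest that exponent $d^{1-\varepsilon}$ is impossible (see \cite{CJZ18,Roh25,JOS26}). To our knowledge, the exponent has remained quadratic for unrelated machines, even for a fixed set of lengths. The same is true for uniform machines with a limit on the number of jobs per machine, which is the problem that election manipulation leads to.

Our main result extends the theorem of Fitzsimmons and Hemaspaandra to unrelated machines, with a subquadratic exponent. For every fixed set of job lengths, the running time is $2^{O(d^{3/2}\log d)}$ (Theorem~\ref{t:unrelated}).

The reason is a general algorithm. Given sets of integer vectors in dimension $d$, with entries of absolute value at most $\Delta$, we decide in time $(2d\Delta)^{O(d^{3/2})}$ whether one vector can be chosen from each set so as to reach a given sum (see Section~\ref{s:choice}). A special case is integer programming with $d$ equations and bounded variables, for which the algorithm of Eisenbrand and Weismantel~\cite{EW20} has exponent $O(d^2)$. Rohwedder and W\k{e}grzycki~\cite{RW25} asked whether time $2^{O(d^{2-\varepsilon})}$ is possible for 0/1 coefficients, and showed this to be equivalent to the same question for variants of closest string, discrepancy minimization, set cover, and set packing. The answer is yes (Corollary~\ref{c:ilp}).

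For uniform machines with a limit on the number of jobs, or with any fixed number of resources, a different argument gives a linear exponent (see Section~\ref{s:manip}). We apply this to manipulation, and we apply the general algorithm to control and bribery (see Section~\ref{s:few}).

\section{Preliminaries}

All numbers are written in binary, and all our algorithms are deterministic. The notation $O^*$ hides a polynomial in the input length whose degree is an absolute constant. To \emph{guess} a value means to try all its possibilities.

\subsection{Scheduling Problems}

\prob{Unrelated-Scheduling}
{Job counts $n_1,\ldots,n_d$, deadlines $D_1,\ldots,D_m$, and lengths $p_{ij}\in\{1,2,\ldots\}\cup\{\infty\}$, where $p_{ij}$ is the length of a job of type $j$ on machine $i$.}
{Can the jobs be assigned so that each machine $i$ has load at most $D_i$?}

Uniform machines correspond to lengths that do not depend on $i$, since speeds can be absorbed into the deadlines. Makespan minimization reduces to the decision problem by binary search.

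\prob{$s$-Resource-Scheduling}
{Distinct nonzero job types $a_1,\ldots,a_d\in\{0,\ldots,p\}^s$ with counts $n_1,\ldots,n_d$, and capacities $b_1,\ldots,b_m\in\N^s$.}
{Can the jobs be assigned so that those on machine $i$ sum to at most $b_i$ in every coordinate?}

\prob{Multiple-Choice-Sum}
{A target $b\in\Z^d$ and nonempty sets $X_1,\ldots,X_n\subseteq\{-\Delta,\ldots,\Delta\}^d$, given as a list of distinct sets with counts.}
{Are there $x_i\in X_i$ with $x_1+\cdots+x_n=b$?}

In the last problem we call $1,\ldots,n$ \emph{slots}, and the members of $X_i$ the \emph{options} of slot $i$.

\subsection{Tools}

We use standard facts on linear programming and lattices~\cite{GLS88}, and the following results.

\begin{itemize}
\item The Steinitz lemma~\cite{GS80}: vectors in $\R^d$ that have norm at most $1$ and sum to zero can be ordered so that all partial sums have norm at most $d$. This holds for every norm.
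\item Transference~\cite{Ban93}: let $L$ be a lattice of rank $q$ whose dual $L^*$ has no nonzero vector of Euclidean length less than $\lambda$. Then every point in the span of $L$ is within distance $q/(2\lambda)$ of $L$. A shortest nonzero vector of $L^*$ can be found in time $O^*(2^{O(q)})$~\cite{MV13}.
\item Natarajan's lemma~\cite{Nat89}: a family of functions \emph{shatters} a set $S$ if two distinct labels can be fixed at each point of $S$ so that all $2^{|S|}$ selections among them occur in the family. A family of functions from $N$ points to $\beta$ labels that shatters no $h$ points has at most $((N+1)\beta^2)^h$ members.
\end{itemize}

\section{Unrelated Machines}

For each machine, take the least common multiple of the finite lengths on that machine, and let $\ell$ be the largest of these numbers.

\begin{theorem}\label{t:unrelated}
Unrelated-Scheduling can be solved in time $O^*((2d\ell)^{O(d^{3/2})})$. For any fixed set of job lengths, this is $O^*(2^{O(d^{3/2}\log d)})$.
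\end{theorem}

\begin{proofs}
As in~\cite{FH19}, we group jobs by the least common multiple. Fix a machine, let $\ell'$ be its least common multiple, and let $X(D)\subseteq\N^d$ be the set of job vectors with load at most $D$. If $D\ge(d+1)\ell'$, then
\[X(D)=X(D-\ell')+X(\ell').\]
Indeed, a vector with load above $D-\ell'\ge d\ell'$ has load at least $\ell'$ in one type, and we can split off jobs of that type with load exactly $\ell'$.

So $X(D)$ is the sum of one set $X(D')$ with $D'<(d+1)\ell'$ and a number of copies of $X(\ell')$. Doing this for every machine gives an instance of Multiple-Choice-Sum with $\Delta=(d+1)\ell$ and target $(n_1,\ldots,n_d)$. Now apply Theorem~\ref{t:choice} below.
\end{proofs}

\section{Choosing One Vector from Each Set}\label{s:choice}

\begin{theorem}\label{t:choice}
Multiple-Choice-Sum can be solved in time $O^*((2d\Delta)^{O(d^{3/2})})$.
\end{theorem}

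Taking $u_j$ copies of $\{0,A_j\}$ for each column $A_j$ gives the following.

\begin{corollary}\label{c:ilp}
Let $A$ be an integer matrix with $d$ rows and entries of absolute value at most $\Delta$. Whether $Ax=b$, $0\le x\le u$ has an integer solution can be decided in time $O^*((2d\Delta)^{O(d^{3/2})})$.
\end{corollary}

We first describe the idea. If a solution nearly maximizes a known linear function, we can delete the options that are bad for this function, and only few slots lose their true option. The remaining options lie in a smaller ellipsoid, and a volume argument shows that this happens only $O(d)$ times. The difficulty is to identify the function. Either all candidates for it lie near a subspace of dimension $O(\sqrt d)$, and we can afford to guess, or there are about $\sqrt d$ independent candidates, and we use them all at once. When no such function is left, there is enough freedom to round a linear program.

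Throughout this section, $k=\lceil\sqrt d\,\rceil$, $q$ is the least positive integer with $2^q>(4q\Delta+1)^d$, and $P=(10dq\Delta)^2$. So $q=O(d\log(2d\Delta))$, and our goal is time $O^*(P^{O(dk)})$. We begin with the proximity argument of~\cite{EW20}.

\begin{lemma}\label{l:few}
In time $O^*(P^{O(d)})$ we can reduce to the case $n\le P^{O(d)}$.
\end{lemma}

\begin{proofs}
Consider the linear relaxation whose variables count how often each option of each distinct set is used. Reject if it is infeasible. A basic solution has at most $2d$ fractional variables. Rounding them gives a choice $x^0$ whose sum is within $2d\Delta$ of $b$ in the maximum norm.

Take a solution that differs from $x^0$ in as few slots as possible. Apply the Steinitz lemma to the nonzero differences minus their mean. This orders the differences so that their partial sums have norm at most $6d\Delta$. These partial sums are distinct by minimality, so fewer than $N=(12d\Delta+1)^d$ slots are changed.

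For each $g\in\{-2\Delta,\ldots,2\Delta\}^d$, mark $N$ slots with $x^0_i+g\in X_i$, or all such slots if there are fewer. A change by $g$ in an unmarked slot can be transferred to an unchanged slot marked for $g$. So we may fix all unmarked slots to $x^0$.
\end{proofs}

\subsection{States}

The algorithm maintains a nonempty set $Y_i\subseteq\Z^{d'}$ of \emph{live} options for each slot. These are some of the members of $X_i$, each extended by $d'-d$ further coordinates. We identify an option with its extension. A \emph{move} of slot $i$ is a difference of two members of $Y_i$. Let $V$ be the span of all moves, and let $Z=\sum_i\conv Y_i$. The affine hull of $Z$ is a translate of $V$.

The state also contains a Euclidean norm $\|\cdot\|$ on $V$, a \emph{center} $c$ in the affine hull of $Z$, an integer $r$, and a set of \emph{frozen} slots, each with one live option. Initially $Y_i=X_i$, the norm is the standard one divided by $P$, $c=b$, $r=P^{k+10}$, and no slot is frozen. Linear functionals on $V$ are measured in the dual norm.

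We will change the state by three operations: lifting, freezing, and trimming. We will see that every branch performs fewer than $P$ operations. Moves initially have norm at most $1/2$, and each operation adds at most $2k/P^2$ to their squared norm. So \emph{all moves always have norm at most $1$}. We also maintain the following property.
\begin{quote}
$(*)$ A sum of at most $q$ moves is zero if its first $d$ coordinates are zero.
\end{quote}

Progress is measured by
\[\Phi=\dim V-\log_P\det(\Z^{d'}\cap V),\]
where the determinant is taken in the current norm. Initially $\Phi\le2d$. The determinant is at most $1$, since the moves span $V$. Hence $\Phi\ge\dim V\ge0$.

If we delete options and restrict the norm to the new span $V'$, the determinant does not decrease. Indeed, the old determinant divided by the new one is the determinant of the lattice projected orthogonally to $V'$. The projected moves span that lattice's space, so this ratio is at most $1$. No operation will increase $\Phi$, and so $\dim V\le 2d$ throughout.

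For the analysis, fix a solution $x^*$. A slot that is not frozen is \emph{good} if $x_i^*$ is live, and \emph{lost} otherwise. A \emph{proxy} is a choice of one live option per slot that agrees with $x^*$ on all good slots. After $t$ operations, the state is \emph{correct} if at most $tr$ slots are lost and the sum of some proxy is within $tP^4r$ of $c$. The initial state is correct. In a correct state at most $Pr$ slots are lost, and so the sum of \emph{every} proxy is within
\[\rho=P^5r\]
of $c$.

\subsection{Three Operations}

\noindent{\bf Lifting.}
Choose a maximal family of moves whose subset sums are distinct, and let $G$ be the matrix with these columns. By $(*)$ and the choice of $q$, it has fewer than $q$ columns. By maximality, every move is a combination of the columns with coefficients in $\{0,\pm1\}$. Let $L$ be the lattice of integer vectors $z$ with $Gz=0$. Lifting applies if $L^*$ contains a nonzero vector $\eta$ of standard length less than $P^{-k-3}$.

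Since $L$ consists of all integer points of its span, $\eta$ is the orthogonal projection of an integer vector $f$ onto that span. So $f-\eta=G^{\mathsf T}\theta$ for some $\theta$. Let $\delta=P^{-k-2}$. For every move $g$, the number $\theta\cdot g$ is within $qP^{-k-3}\le\delta/2$ of an integer.

Fix $y_i^0\in Y_i$, and append to each $y\in Y_i$ the integer nearest to $\theta\cdot(y-y_i^0)$. The functional $\xi(x,x')=x'-\theta\cdot x$ has absolute value at most $\delta$ on every extended move. Define the new norm by
\[\|(x,x')\|^2=\|x\|^2+\Bigl(\frac{\xi(x,x')}{P\delta}\Bigr)^2.\]

\begin{lemma}\label{l:lift}
Lifting preserves $(*)$ and lowers $\Phi$ by $k$. One of $n$ guesses for the new center preserves correctness.
\end{lemma}

\begin{proofs}
If a sum of at most $q$ moves vanishes in the old coordinates, its new coordinate is an integer of absolute value at most $q\delta<1$. This gives $(*)$.

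The $j$th column of $G$ receives new coordinate $f_j$. Take $z\in L$ with $\eta\cdot z\ne0$. The corresponding combination of the extended columns is $(0,\eta\cdot z)$, so the new span is $V\times\R$. The dimension rises by $1$ and the determinant is multiplied by $1/(P\delta)=P^{k+1}$.

On the new $Z$, the functional $\xi$ ranges over a known interval of length at most $n\delta$. Guess its value at the sum of the proxy to within $\delta$, and extend $c$ so that $\xi(c)$ is the guessed value. The distance to that sum grows by at most $1/P$.
\end{proofs}

\noindent{\bf Freezing.}
A \emph{witness} for a nonzero move $g$ consists of at most $q$ slots and one nonzero move from each, with sum $g$. By $(*)$, there are $P^{O(d)}$ distinct moves, and a witness avoiding given slots can be found, if there is one, by dynamic programming on the first $d$ coordinates.

For each $g$, greedily collect $2Pr$ witnesses on disjoint sets of slots. Freezing applies if this gets stuck for some $g$. We then freeze all slots in the witnesses collected for that $g$, keeping one arbitrary option in each. We restrict the norm to the new span and project $c$ orthogonally onto the new affine hull.

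\begin{lemma}\label{l:freeze}
Freezing affects at most $P^2r$ slots, preserves correctness, and does not increase $\Phi$. It happens fewer than $q$ times on each branch.
\end{lemma}

\begin{proofs}
At most $2Prq\le P^2r$ slots are frozen, so the sum of the proxy changes by at most $P^2r$. Projecting $c$ does not increase its distance from the new sum. We have already seen that deleting options does not increase $\Phi$.

Suppose that moves $g_1,\ldots,g_q$, belonging to slots $i_1,\ldots,i_q$, cause freezing in this order. Slot $i_j$ alone is a witness for $g_j$, so it is frozen in the $j$th of these operations. In particular, the slots are distinct. By the choice of $q$, some nontrivial combination of the $g_j$ with coefficients in $\{0,\pm1\}$ vanishes in the first $d$ coordinates. Let $j$ be its least index. By $(*)$, the combination vanishes in all coordinates that existed at the $j$th freezing. Its later terms therefore give a witness for $g_j$ that avoids the slots frozen then. So the greedy collection was not stuck, a contradiction.
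\end{proofs}

\noindent{\bf Trimming.}
For a functional $\pi$ on $V$, the \emph{regret} of $y\in Y_i$ is $\max_{y'\in Y_i}\pi(y'-y)$. Let $\loss(\pi)$ be the total regret of $x^*$ on the good slots.

Trimming takes functionals $\pi_1,\ldots,\pi_h$ of norm at most $1$, with $h\le2k$, and a tolerance $\tau$ with $P^{-23}\le\tau\le1$. For $j=1,\ldots,h$ in turn, it deletes every option whose current regret for $\pi_j$ exceeds $\tau$. Every remaining move has $|\pi_j(g)|\le\tau$. On the new span $V'$, the norm becomes
\[\|x\|_{\rm new}^2=\|x\|^2+\sum_{j=1}^h\Bigl(\frac{\pi_j(x)}{P\tau}\Bigr)^2.\]

\begin{lemma}\label{l:trim}
\begin{enumerate}
\item If $\sum_j\pi_j(x)^2\ge(P^2\tau)^2\|x\|^2$ on a subspace of $V$ of dimension $a$, then trimming lowers $\Phi$ by at least $a$.
\item If $\sum_j\loss(\pi_j)\le\tau r$, then one of $P^{O(k)}$ guesses for the new center preserves correctness.
\end{enumerate}
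\end{lemma}

\begin{proofs}
Suppose that the dimension drops by $e$. The given subspace meets $V'$ in dimension at least $a-e$, and there the norm grows by a factor of at least $P$. It decreases nowhere. So the determinant grows by a factor of at least $P^{\max(a-e,0)}$, which proves the first part.

Deletions only lower the regrets of surviving options. So at most $\sum_j\loss(\pi_j)/\tau\le r$ slots become lost. Change the proxy on the lost slots to get a new proxy, with sum $u$. This moves the sum by at most $Pr$ in the old norm, and $\|u-c\|\le\rho$.

For each $j$, guess an interval of length $\tau r$ containing $\pi_j(u-c)$. There are $P^{O(1)}$ choices for each. The points of the new affine hull that are consistent with these intervals form a convex set containing $u$. Let $c'$ be its nearest point to $c$ in the old norm. Then $\|u-c'\|\le\|u-c\|$, and so
\[\|u-c'\|_{\rm new}\le\|u-c\|+hr/P.\]
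Altogether the distance has grown by at most $Pr+r\le P^4r$.
\end{proofs}

\subsection{The Algorithm}

Let $R=r/P^4$. Call the state \emph{deep} if $\loss(\pi)\ge R$ for every $\pi$ of norm $1$.

\begin{lemma}\label{l:shallow}
There is a trimming step with $P^{O(k)}$ guesses such that, if the state is correct and not deep, some guess preserves correctness. On every branch, either $\Phi$ falls by at least $1$ and $r$ is unchanged, or $\Phi$ falls by at least $k$ and $r$ is multiplied by $P^{29}$.
\end{lemma}

For a vector $u$, let LP$(u)$ be the linear program that chooses a convex combination of the live options in each slot, with total $u$, at least cost. The $j$th variable has cost $H^j$, where $H-2$ bounds the absolute values of all subdeterminants of the constraint matrix. No circuit of the matrix has cost zero, so an optimal solution is always unique. A choice of live options is \emph{canonical} if it is the optimal solution of LP$(u)$ for its own sum $u$.

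\begin{lemma}\label{l:deep}
Suppose that the state is correct and deep, and that neither lifting nor freezing applies. Then some solution differs from a canonical choice in at most $P^4r$ slots.
\end{lemma}

\begin{proofs}[Proof of Theorem~\ref{t:choice}]
Apply Lemma~\ref{l:few}. Lift or freeze as long as one of these applies. Then guess whether the state is deep. If not, use Lemma~\ref{l:shallow} and repeat.

Since $0\le\Phi\le2d$, each branch has at most $2d/k$ lifts, at most $2d$ trims, and fewer than $q$ freezes. This is fewer than $P$ operations, as promised. Also, $r$ is raised at most $2d/k$ times, so $r\le P^{O(k)}$. The number of branches is at most
\[n^{2d/k}\,P^{O(dk)}=P^{O(dk)}.\]

If we guess that the state is deep, we also guess the sum $u$ of the canonical choice in Lemma~\ref{l:deep}. Its first $d$ coordinates are within $2\Delta P^4r$ of $b$, which gives $P^{O(dk)}$ possibilities. Each of the at most $2d/k$ added coordinates has at most $n+1$ possibilities given the earlier ones, because its functional $\xi$ lies in a known interval of length $n\delta$.

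We recover the canonical choice by solving LP$(u)$. We then search the original sets $X_i$ for a solution that differs from it in at most $P^4r$ slots. This is done by dynamic programming over the slots, keeping the number of changes and their sum in the first $d$ coordinates. There are $P^{O(dk)}$ table entries. We accept only if a solution is found. If there is a solution, the branch with the right guesses finds one.

All computations are rational. An operation multiplies the bit length of the numbers in the state by at most $d^{O(1)}$, or by $q^{O(1)}$ if it is a lift. The total factor $d^{O(q)}q^{O(k)}$ is within $P^{O(dk)}$.
\end{proofs}

We now supply the two remaining proofs.

\bigskip
\begin{proofs}[Proof of Lemma~\ref{l:shallow}]
Take a grid of $P^{O(d)}$ points in the affine hull of $Z$, all within $2\rho$ of $c$, such that every point within $\rho+2R$ of $c$ is within $R$ of the grid. Call a grid point \emph{outer} if it is not in $Z$. For each outer point $w$, find a violated facet of $Z$. After scaling, this gives a functional $\pi_w$ with norm in $[1/2,1]$ and $\pi_w(z-w)<0$ for all $z\in Z$. If $u$ is the sum of any proxy, then
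\begin{equation}\label{e:loss}
\loss(\pi_w)\le\max_{z\in Z}\pi_w(z-u)\le\pi_w(w-u).
\end{equation}
Let $\varepsilon=P^{-10}$. Greedily select functionals $\pi_w$, each at distance more than $\varepsilon$ from the span of those selected before. Stop when there are $2k$ of them or no more can be selected.

\smallskip
\noindent{\bf Many Directions.}
Suppose that $2k$ functionals are selected. Multiply $r$ by $P^{29}$ and trim with all of them, using $\tau=P^{-23}$. In terms of the old $r$, (\ref{e:loss}) bounds their total loss by $2k\cdot3\rho\le P^6r=\tau P^{29}r$. So the second part of Lemma~\ref{l:trim} applies.

Let $\sigma_1\ge\cdots\ge\sigma_{2k}$ be the singular values of the map $V\to\R^{2k}$ given by these functionals. Their product is at least $\varepsilon^{2k}$, and it is at most $P^k\sigma_k^k$ since $\sigma_1\le P$. Hence $\sigma_k\ge\varepsilon^2/P=P^2\tau$. By the first part of Lemma~\ref{l:trim}, $\Phi$ falls by at least $k$.

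\smallskip
\noindent{\bf Few Directions.}
Otherwise all $\pi_w$ are within $\varepsilon$ of a subspace $S$ of dimension less than $2k$. Partition the outer points into $P^{O(k)}$ groups so that $|\pi(w-w')|\le R$ whenever $w,w'$ are in one group and $\pi\in S$ has norm at most $1$. Guess a group, take its first member $w'$, and trim with $\pi_{w'}$ and $\tau=P^{-3}$. (If there is no outer point, abandon the branch.) Since $\pi_{w'}$ has norm at least $1/2\ge P^2\tau$, $\Phi$ falls by at least $1$.

Suppose that the state is correct and that $\loss(\pi)<R$ for some $\pi$ of norm $1$. Take a proxy with zero regret for $\pi$ on the lost slots, and let $u$ be its sum. Then $\pi(z-u)<R$ for all $z\in Z$. Let $e$ be the unit vector with $\pi(e)=1$, and let $w$ be a grid point within $R$ of $u+2Re$. Then $w$ is outer and $\|w-u\|\le3R$. If we guess the group of $w$, then (\ref{e:loss}) gives
\[\loss(\pi_{w'})\le\pi_{w'}(w'-w)+\pi_{w'}(w-u)\le(R+4\rho\varepsilon)+3R\le5R\le\tau r.\]
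So the second part of Lemma~\ref{l:trim} applies.
\end{proofs}

\begin{proofs}[Proof of Lemma~\ref{l:deep}]
We set aside some slots for correcting errors, round a linear program on the other good slots, and then correct the error. The algorithm does not need to know any of these sets of slots.

Let $G$ and $L$ be as in the definition of lifting, and let $M=P^{k+4}$. For each column $g$ of $G$, choose $2M$ witnesses consisting of good slots, with all chosen witnesses disjoint. This is possible because $g$ has $2Pr$ disjoint witnesses, at most $Pr$ slots are lost, and the set $F$ of all chosen slots has
\[|F|\le2Mq^2\le P^{k+5}\le R.\]
A witness for $g$ gives two settings of its slots, \emph{off} and \emph{on}, whose sums differ by $g$. For each $g$, set $M$ witnesses off and $M$ on. Let $y_i$, for $i\in F$, be the resulting options. By switching witnesses we can add $Gz$ to their sum, for any integer $z$ with $|z|_\infty\le M$.

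Let $I$ be the set of good slots outside $F$, and let
\[u'=\sum_{i\in I\cup F}x_i^*-\sum_{i\in F}y_i,\qquad Z_I=\sum_{i\in I}\conv Y_i.\]
Both lie in the same translate of $V$. For every $\pi$ of norm $1$,
\[\max_{z\in Z_I}\pi(z-u')=\loss(\pi)-\sum_{i\in F}(\text{regret of }y_i)\ge R-|F|\ge0.\]
So no functional separates $u'$ from $Z_I$, and $u'\in Z_I$.

Solve LP$(u')$ restricted to the slots in $I$. The optimum is a basic solution, so it is fractional in at most $\dim V\le2d$ slots. By duality, there is a vector $\lambda$ such that every option $y$ that it uses minimizes $\operatorname{cost}(y)-\lambda\cdot y$ within its slot. For $i\in I$, let $x_i^\circ$ be an option that it uses. For every other slot, let $x_i^\circ$ be any live option minimizing this expression. The same $\lambda$ certifies that $x^\circ$ is canonical.

Let $e=u'-\sum_{i\in I}x_i^\circ$. This is a sum of at most $2d$ convex combinations of moves, so $e=G\alpha$ for a real vector $\alpha$ with $|\alpha|_\infty\le2d$. It is also a sum of moves, since
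\[e=\sum_{i\in I}(x_i^*-x_i^\circ)+\sum_{i\in F}(x_i^*-y_i).\]
So $e=Gz'$ for an integer vector $z'$, and $z'-\alpha$ is in the span of $L$. Since lifting does not apply, transference gives $z''\in L$ within $qP^{k+3}/2$ of $z'-\alpha$. Then $z=z'-z''$ satisfies $Gz=e$ and $|z|_\infty\le2d+qP^{k+3}/2\le M$.

Use $x^\circ$ on $I$, switch witnesses in $F$ to add $e$, and use $x^*$ on the lost and frozen slots. The sum over the good slots is that of $x^*$, so this is a solution. It differs from $x^\circ$ in at most $|F|+Pr+qP^2r\le P^4r$ slots.
\end{proofs}

\section{Manipulation and Several Resources}\label{s:manip}

Consider a scoring vector $\langle\alpha_0,\alpha_1^{m_1},\ldots,\alpha_C^{m_C},0^{m_{C+1}}\rangle$ with $\alpha_0\ge\alpha_1>\cdots>\alpha_C>0$. Manipulation by $k$ voters is equivalent to scheduling $km_j$ jobs of each length $\alpha_j$, $1\le j\le C$, on machines with individual deadlines and at most $k$ jobs each~\cite[Theorem~4]{FH19}. (This equivalence goes back to Hemaspaandra and Schnoor~\cite{HS16}.) That is 2-Resource-Scheduling with job types $(\alpha_j,1)$.

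\begin{theorem}\label{t:resource}
For every fixed $s$, $s$-Resource-Scheduling can be solved in time $O^*((2p)^{O(d)})$.
\end{theorem}

\begin{corollary}
High-multiplicity manipulation can be solved in time $O^*((2\alpha_1)^{O(C)})$, with the scoring vector part of the input.
\end{corollary}

The algorithm in~\cite[Theorem~6]{FH19} needs $m_1,\ldots,m_C$ to be fixed. The $n$-fold method does not, but its exponent is quadratic in $C$.

Our proof combines a cone decomposition in the style of Cslovjecsek et al.~\cite{CKL24} with Rohwedder's pivot argument~\cite{Roh25}. There is one pivot for each of many rays, and the main additional step is to show that few combinations of pivots need to be tried.

\bigskip
\begin{proofs}[Proof of Theorem~\ref{t:resource}]
Call a number \emph{small} if it is at most $(2p)^{O(1)}$, with the constant depending on $s$. Note that $d$ is small. Reject if the total demand exceeds the total capacity in some resource. Otherwise add the unit vectors as job types, with counts that use up the spare capacity. Now every machine must be filled exactly. That is, we need $Ax_i=b_i$, where $A$ has the job types as columns. A \emph{basis} is an invertible $s\times s$ submatrix $B$ of $A$. The number $\beta$ of bases and the largest value $\omega$ of $|\det B|$ are small.

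\smallskip
\noindent{\bf Blocks.}
Intersect the cones of all bases whose cone contains $b_i$. The intersection is defined by inequalities with small integer coefficients. So its extreme rays have primitive integer generators with small entries, which we simply call \emph{rays}. The total number of rays is small. By Carath\'eodory's theorem we can write $b_i=\sum_\gamma\lambda_{i\gamma}\gamma$, with nonnegative coefficients and at most $s$ of these rays.

If the cone of $B$ contains $\gamma$, let the \emph{block} $z(\gamma,B)\in\N^d$ be $|\det B|\,B^{-1}\gamma$, padded with zeros. Its \emph{weight} is $|\det B|$, and $Az(\gamma,B)=|\det B|\,\gamma$.

Any $x_i\ge0$ with $Ax_i=b_i$ is a convex combination of basic solutions $B^{-1}b_i=\sum_\gamma\lambda_{i\gamma}B^{-1}\gamma$. So it is a nonnegative combination of blocks, with total weight $\lambda_{i\gamma}$ on each ray. Round the coefficients down. This shows that every schedule can be \emph{packed}: on each machine $i$ we can form disjoint blocks of jobs so that, for each of its rays $\gamma$, the $\gamma$-blocks have total weight in $[\lambda_{i\gamma}-\beta\omega,\lambda_{i\gamma}]$. We call these $\gamma$-blocks a \emph{part}.

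\smallskip
\noindent{\bf Few Pivot Functions.}
For $B\ne B'$, the \emph{trade} $(\gamma,B,B')$ replaces $|\det B'|$ blocks $z(\gamma,B)$ by $|\det B|$ blocks $z(\gamma,B')$ within a part. It preserves the weight of the part and the load of the machine. It changes the job counts by a vector whose entries are bounded in absolute value by a small integer $\Gamma\ge1$. Let $K=4d\Gamma$ and $T=\beta\omega(K\omega+1)$.

Among all packed schedules, take one whose vector of total block counts, indexed by the pairs $(\gamma,B)$, is lexicographically least. Call a part \emph{heavy} if $\lambda_{i\gamma}\ge T$. This depends only on the input. For each ray with a heavy part, its \emph{pivot} is a basis carrying the most weight in its heavy parts. Some heavy part has at least a $1/\beta$ fraction of its weight in pivot blocks. That part contains at least $K\omega$ pivot blocks, which is enough for $K$ trades away from the pivot.

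Consider any $2d$ trades $(\gamma_j,B_j,B_j')$ on distinct rays. Since $(K+1)^{2d}>(4dK\Gamma+1)^d$, some nonzero integer combination of them, with coefficients $|e_j|\le K$, leaves the job counts unchanged. It does change the block counts, and we choose its sign so that they decrease lexicographically. The pivot function cannot take the value $B_j$ at all $\gamma_j$ with $e_j\ge0$ and $B_j'$ at all $\gamma_j$ with $e_j<0$, since we could then carry out the combination.

So for every $2d$ rays and every choice of two bases at each, we can compute a forbidden selection by brute force. By Natarajan's lemma, only $(2p)^{O(d)}$ functions avoid all forbidden selections. This also holds on every subset of the rays, so we can list these functions by adding one ray at a time. We guess the pivot function from this list.

\smallskip
\noindent{\bf Cutting the Machines.}
Let $\delta_\gamma$ be the weight of a pivot block of $\gamma$, and let $Q_\gamma=\beta\omega\delta_\gamma\le T/3$. For each heavy part, cut off from machine $i$ exactly $\mu_{i\gamma}=\lfloor\lambda_{i\gamma}/Q_\gamma\rfloor-2$ new machines of capacity $Q_\gamma\gamma$. All capacities now have small entries. A schedule for the new instance clearly gives one for the old instance.

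For the converse, suppose that we guessed the pivots correctly. Fix $\gamma$, and write $\delta$ and $Q$ for $\delta_\gamma$ and $Q_\gamma$. Divide the weight of each heavy part into $\mu_{i\gamma}$ bins of size $Q$ and a last bin, which has size at least $Q$. If the heavy parts have total weight $W$, there are at most $W/Q$ bins.

Among any $\delta$ integers, some nonempty subfamily has sum divisible by $\delta$. So the nonpivot blocks of a part split into groups of at most $\delta$ blocks, each of weight divisible by $\delta$, and fewer than $\delta$ leftover blocks. Put the leftovers in the last bin of that part. The free space in every bin is now divisible by $\delta$.

Place the groups one at a time. The pivot blocks are still unplaced and weigh at least $W/\beta$. So some bin has free space at least $Q/\beta=\omega\delta$, and the next group fits there. Finally, the pivot blocks fill all bins exactly. Each bin of size $Q$ fills a new machine. The last bins of machine $i$, together with its jobs outside heavy parts, fill what remains of it.

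The new instance is solved by the next lemma.
\end{proofs}

\begin{lemma}
If all capacities have small entries, we can decide in time $O^*((2p)^{O(d)})$ whether the jobs fill the machines exactly, even if the number of machines of each capacity is given in binary.
\end{lemma}

\begin{proofs}
We use the halving method of Jansen and Rohwedder~\cite{JR23}. Let $U$ bound the entries of the capacities, let $h$ be the number of distinct capacities, and let $E=(h+d)U$. These are small. Let $\mathcal M_j$ be the collection of machines obtained by dividing each count by $2^j$ and rounding down. It consists of two copies of $\mathcal M_{j+1}$ and at most $h$ extra machines.

Suppose that job vector $v$ fills $\mathcal M_j$. Set aside the extra machines, and pair the others by capacity. The differences within pairs have entries of absolute value at most $U$. They can be given signs so that the signed sum has maximum norm at most $dU$: take a vertex of the polytope of coefficients in $[-1,1]$ that give sum zero, and round its at most $d$ other coefficients to the nearest sign. This yields two fillings of $\mathcal M_{j+1}$, each within $E/2$ of $v/2$.

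Let $\vec n$ be the vector of job counts. By induction, at level $j$ we only need job vectors within $E$ of $\vec n/2^j$. There are $(2p)^{O(d)}$ of these. We compute them level by level, starting from the empty collection. At each level we add two vectors from the previous level and a filling of the extra machines, found by ordinary dynamic programming.
\end{proofs}

\section{Few Candidates}\label{s:few}

For a fixed number $m$ of candidates, high-multiplicity control by adding or deleting voters is in P for every scoring rule~\cite[Theorem~10]{FH19}. For polynomially bounded coefficients, the methods of Knop, Kouteck\'y, and Mnich~\cite{KKM20} give dependence $2^{O(m^2\log m)}$. Theorem~\ref{t:choice} lowers this to $2^{O(m^{3/2}\log m)}$.

\begin{corollary}
For a scoring vector with $m$ coefficients in $\{0,\ldots,\alpha\}$, high-multiplicity constructive control by adding voters, constructive control by deleting voters, and bribery can be solved in time $O^*((2m\alpha)^{O(m^{3/2})})$.
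\end{corollary}

\begin{proofs}
Use one coordinate for the lead of the preferred candidate over each rival, and one for the number of voters added, deleted, or bribed. Each voter is a slot whose options are that voter's possible contributions. Enough copies of sets $\{0,-e_j\}$ for the leads, and $\{0,e_m\}$ for the last coordinate, turn the required inequalities into equations. Here $e_j$ is the $j$th unit vector.
\end{proofs}

\section{Conclusions and Future Work}

For a fixed set of job lengths, high-multiplicity scheduling on unrelated machines does not need a quadratic exponent, and neither does integer feasibility with few equations and bounded variables. On uniform machines with a fixed number of resources, the exponent is linear.

We did not obtain a linear exponent in general. Can Multiple-Choice-Sum be solved in time $O^*((2d\Delta)^{O(d)})$? Our exponent $3/2$ comes from balancing the two cases of Lemma~\ref{l:shallow}. We also leave open whether the least common multiple in Theorem~\ref{t:unrelated} can be replaced by the largest length, and whether Corollary~\ref{c:ilp} extends to objective functions with large coefficients.

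\end{document}
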